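\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\CatSp}{\mathrm{CatSp}}
\newcommand{\PrL}{\mathrm{Pr^L}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Adj}{\mathrm{Adj}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\lax}{\mathrm{lax}}
\newcommand{\oplax}{\mathrm{oplax}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\co}{\mathrm{co}}
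\newcommand{\coop}{\mathrm{coop}}
\newcommand{\hop}{\mathrm{hop}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bM}{\mathbb M}
\newcommand{\bN}{\mathbb N}
\newcommand{\mA}{\mathcal A}
\newcommand{\mC}{\mathcal C}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mS}{\mathcal S}
\newcommand{\mT}{\mathcal T}
\newcommand{\mV}{\mathcal V}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{\textsc{Hyperoctahedral Symmetry of Higher Categories with Adjoints}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gray tensor product is not commutative, and the only symmetries of the theory of $(\infty,n)$-categories are the $2^n$ dualities. The cobordism hypothesis suggests that both facts change once the cells below the top dimension have adjoints. We show that $(\infty,n)$-categories with adjoints are equivalent to $n$-uple complete Segal spaces with companions and conjoints in every pair of directions. This description treats all directions alike. It yields an action of the hyperoctahedral group on the category of $(\infty,n)$-categories with adjoints, extending the dualities, and it makes the Gray tensor product coherently commutative up to this action. We deduce that the tensor product of categorical spectra with adjoints is symmetric monoidal. We also construct, without using the cobordism hypothesis, an action of the hyperoctahedral group on the fully dualizable objects of any symmetric monoidal $(\infty,n)$-category.
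\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The geometry of the Gray tensor product}

Oriented category theory, as developed by Gepner and Heine \cite{GH}, treats higher categories as geometric objects and the Gray tensor product $\boxtimes$ as their product. Two basic features of geometry are missing from this picture. First, the product of manifolds is commutative, while $X\boxtimes Y$ and $Y\boxtimes X$ are usually inequivalent. For this reason the notions of the theory come in an oriented and an antioriented version, and the tensor product of categorical spectra \cite{Mas} is only associative. Second, the orthogonal group acts on $\mathbb R^n$, while the automorphisms of the category of $n$-categories are just the $2^n$ dualities \cite{BSP}. The common cause is that the $n$ directions of composition in an $n$-category come in a fixed order.

The cobordism hypothesis predicts where the missing geometry is to be found. An $n$-category \emph{has adjoints} if every cell of dimension $0<k<n$ has a left and a right adjoint. Nothing is asked of the $n$-cells. One expects $O(n)$ to act on the category $n\Cat^\adj$ of such $n$-categories \cite[\S4.4]{Lur}, \cite{Dag}, and the cobordism hypothesis implies that $O(n)$ acts on fully dualizable objects \cite[\S2.4]{Lur}. One also expects the tensor product of categorical spectra to become commutative when adjoints are imposed \cite{Mas}.

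We prove the commutativity statement. We construct both actions for the hyperoctahedral group
\[
H_n=O(1)\wr\Sigma_n\subset O(n)
\]
of signed permutation matrices, in all dimensions.

\subsection{Grids}

The \emph{grid nerve} of an $n$-category $C$ is the $n$-uple simplicial space
\[
N(C)(a_1,\dots,a_n)=\Map([a_1]\boxtimes\cdots\boxtimes[a_n],C).
\]
Fixing all but two variables gives a double category. If the two variables are adjacent, this double category has companions: an arrow can be turned from one direction into the other. For variables that are not adjacent this fails, because moving one direction past another exchanges lax and oplax squares. But a lax square can be made oplax by taking the adjoint of its $2$-cell, and an arrow can be reversed by taking its adjoint. We show that these observations completely describe $n$-categories with adjoints, as summarized in the following table.
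\[
\begin{tabular}{|c|c|c|}
\hline
 & $n$-categories & $n$-categories with adjoints\\
\hline\hline
Grid nerve & companions in adjacent directions & companions and conjoints in all directions\\
\hline
Acting group & $O(1)^n$ & $O(1)\wr\Sigma_n$\\
\hline
Gray product & associative & graded commutative\\
\hline
\end{tabular}
\]

\subsection{Main results}

We call a complete double category \emph{isotropic} if every arrow, vertical or horizontal, has a companion and a conjoint. An $n$-uple complete Segal space is isotropic if every double category obtained by fixing all but two variables is isotropic.

\begin{theorem}[Theorem \ref{isotropy}]
The grid nerve is an equivalence from $n\Cat^\adj$ to the category of isotropic $n$-uple complete Segal spaces.
\end{theorem}

Isotropy is unaffected by permuting or reversing variables. Write $L:n\Cat\to n\Cat^\adj$ for the functor that freely adds adjoints.

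\begin{theorem}[Theorem \ref{action}]
The action of $O(1)^n$ on $n\Cat^\adj$ by dualities extends to an action of $H_n$. These actions and the products
\[
m\Cat^\adj\times n\Cat^\adj\to(m+n)\Cat^\adj,\qquad (X,Y)\mapsto L(X\boxtimes Y),
\]
form a lax symmetric monoidal functor $\coprod_n BH_n\to\PrL$.
\end{theorem}

In particular, a block permutation carries $L(X\boxtimes Y)$ to $L(Y\boxtimes X)$. This twist disappears after stabilization. A \emph{categorical spectrum with adjoints} is a sequence of pointed $n$-categories with adjoints $X_n$, together with equivalences $X_n\simeq\Mor_{X_{n+1}}(*,*)$. Examples are spectra, and the deloopings of any symmetric monoidal $n$-category with duals.

\begin{theorem}[Theorem \ref{symmetric}]
The tensor product of categorical spectra with adjoints refines to a presentably symmetric monoidal structure.
\end{theorem}

This structure has a universal property (Corollary \ref{universal}). Its construction has the following consequence.

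\begin{corollary}[Corollary \ref{dualizable}]
Every symmetric monoidal $n$-category with duals is naturally a homotopy fixed point for the action of $H_n$ on $n\Cat^\adj$. Hence $H_n$ acts naturally on the space of fully dualizable objects of any symmetric monoidal $n$-category.
\end{corollary}

We do not construct an action of the whole orthogonal group. We compare our action on dualizable objects with the prediction of the cobordism hypothesis only for Picard groupoids, where both are given by the $J$-homomorphism (Example \ref{J}).

\subsection{Relation to other work}

The closest earlier work is Masuda's thesis \cite{Mas}. It constructs the tensor product of categorical spectra as an associative monoidal structure, and studies its compatibility with adjoints. Categorical spectra are also developed by Stefanich \cite{Ste} and by Heine \cite{Hei1,Hei2}. The action of $O(n)$ on $n$-categories with adjoints is proposed by Lurie \cite{Lur}, and the authors of \cite{Dag} conjecture that the full automorphism group is $PL(n)$.

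Our main input is Loubaton's classification of double categories with companions \cite{Lou}, which settles conjectures of Gaitsgory and Rozenblyum \cite{GR}; see also \cite{LR,Rui}. Companions and conjoints are due to Grandis and Par\'e \cite{GP}.

Three of our auxiliary statements are versions of known ones, and we prove them in the form we need. Proposition \ref{grid} is a homotopical form of the theorem of Al-Agl, Brown and Steiner \cite{AABS}. It is close to the results of \cite{Lou}, and Keidar and Neuhauser \cite{KN} also approach the Gray tensor product through lax grids. Proposition \ref{arrows} goes back to Kelly's doctrinal adjunction \cite{Kel} and to Johnson-Freyd and Scheimbauer \cite{JFS}; compare also \cite{Mas}. Lemma \ref{semistable} adapts the comparison, for semistable symmetric spectra, of the telescope with B\"okstedt's colimit over injections \cite{Shi}.

\subsection{Notation and terminology}

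\begin{enumerate}[(1)]
\item An $n$-category is a univalent $(\infty,n)$-category, and a category is a $1$-category. We write $n\Cat$ for the category of small $n$-categories, $\Cat=1\Cat$, and $\mS$ for the category of spaces. The category $\infty\Cat$ is the limit along the core functors $\iota_n$.
\item We write $\Mor_C(x,y)$ for morphism $\infty$-categories. The suspension $S(K)$ has two objects $0,1$ and $\Mor_{S(K)}(0,1)=K$.
\item We identify an $n$-category $C$ with the Segal object $[m]\mapsto C_m$ in $(n-1)\Cat$ such that $C_0$ is a space and the underlying Segal space is complete \cite{Hau}. Thus $\Map(K,C_m)$ is the space of maps to $C$ from the wedge of $m$ copies of $S(K)$.
\item A $2$-category has adjoints if every $1$-cell has both adjoints. For $n>2$, an $n$-category $C$ has adjoints if $\iota_2C$ does and every $(n-1)$-category $\Mor_C(x,y)$ does. For $n\le1$ there is no condition.
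\item We write $\Adj$ for the strict $2$-category generated by an adjunction. By \cite{RV}, a $1$-cell of a $2$-category that has a right, or left, adjoint extends uniquely to a functor from $\Adj$. It follows that $n\Cat^\adj\subset n\Cat$ is an accessible localization. In particular it is closed under limits.
\item We write $\PrL$ for the symmetric monoidal category of presentable categories and left adjoints. Its colimits are the limits along right adjoints.
\end{enumerate}

\section{Higher categories as multiple categories}

\subsection{The Gray tensor product}

We use the following facts, for which we refer to \cite{Cam}, \cite{Mae} and \cite[\S\S3.1, 3.6, 3.8]{GH}.

\begin{enumerate}[(G1)]
\item The Gray tensor product is a presentably monoidal structure on $\infty\Cat$ whose unit is the point. The product of an $m$-category and an $n$-category is an $(m+n)$-category. The right adjoints of $K\boxtimes-$ and $-\boxtimes K$ are $\Fun^\lax(K,-)$ and $\Fun^\oplax(K,-)$. For $K=[1]$ and a strict $2$-category whose invertible cells are identities, they give the classical $2$-categories of arrows, lax or oplax squares, and modifications.
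\item The dualities $\op$ and $\co$, which reverse the cells of odd and of even dimension, reverse the order of the Gray tensor product.
\item Collapsing each $K\boxtimes\{i\}$ in $K\boxtimes[m]$ to a point gives the wedge of $m$ copies of $S(K)$, naturally in $K$ and $[m]$. The fiber of $\Fun^\oplax(S(K),C)\to C\times C$ over $(x,y)$ is $\Fun^\oplax(K,\Mor_C(x,y))$.
\item Let $P$ be one of the functors $\Fun^\lax([1],-)$ and $\Fun^\oplax([1],-)$. For arrows $p:x\to y$ and $q:x'\to y'$ of $C$, put $M=\Mor_C(x,y')$. Then
\[
\Mor_{PC}(p,q)\simeq\Mor_C(x,x')\times_M P'M\times_M\Mor_C(y,y'),
\]
where $P'$ is again one of these two functors.
\end{enumerate}

The first statement of (G3) is usually given for $m=1$. The general case follows by writing $[m]$ as a wedge. It is natural in $[m]$ because the space of natural maps $K\to K^{\times m}$ is contractible.

\begin{lemma}\label{collapse}
Collapsing $K\boxtimes\{0\}\boxtimes K'$ and $K\boxtimes\{1\}\boxtimes K'$ in $K\boxtimes[1]\boxtimes K'$ to two points gives $S(K\boxtimes K'^{\,\coop})$, naturally in $K$ and $K'$.
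\end{lemma}

\begin{proof}
Apply $\co$ to (G3) and use $S(Z)^\co\simeq S(Z^\op)$. This shows that collapsing the ends of $[1]\boxtimes K'$ gives $S(K'^{\,\coop})$, which is also the result of collapsing the ends of $K'^{\,\coop}\boxtimes[1]$. Since $K\boxtimes-$ preserves colimits, we may replace $K\boxtimes[1]\boxtimes K'$ by $K\boxtimes K'^{\,\coop}\boxtimes[1]$. Now apply (G3).
\end{proof}

\subsection{Squares and companions}

A \emph{double category} is a bisimplicial space $\bD_{a,b}$ that is a complete Segal space in the vertical variable $a$ and a Segal space in the horizontal variable $b$. It is \emph{complete} if it is also complete in $b$ for every $a$. Its \emph{vertical category} is $\bD_{\bullet,0}$. We write $\bD^\hop$ for the result of reversing the horizontal variable.

A vertical arrow $u:x\to y$ and a horizontal arrow $f:x\to y$ are \emph{companions} if there are two squares as follows. One has $u$ and $f$ as its left and top edges, the other has them as its right and bottom edges, and the remaining edges are identities. The horizontal and vertical composites of the two squares are required to be equivalent, relative to their boundaries, to the identity squares on $f$ and on $u$. \emph{Conjoints} are companions in $\bD^\hop$. Maps of double categories preserve companions, and composites of companions are companions \cite{GP,Rui}.

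\begin{notation}
For a functor $K\to\mK$ from a category to a $2$-category, put
\[
\check C(K\to\mK)_{a,b}=\Map([a]\boxtimes[b],\mK)\times_{\Map([a],\mK)^{b+1}}\Map([a],K)^{b+1},
\qquad
\Sq(\mK)=\check C(\iota_1\mK\to\mK).
\]
\end{notation}

The vertical category of $\check C(K\to\mK)$ is $K$, and a square is a $2$-cell of $\mK$ between the two composites of its boundary. Unwinding the definitions, $u$ and $f$ are companions exactly when $f$ is equivalent to the image of $u$. In $\Sq(\mK)$, a pair of conjoints is an adjunction in $\mK$.

The following is the case $n=1$ of the first theorem in the introduction of \cite{Lou}.

\begin{theorem}[Loubaton]\label{loubaton}
The functor $\check C$ is an equivalence from the category of essentially surjective functors $K\to\mK$ to the category of double categories in which every vertical arrow has a companion.
\end{theorem}

In particular, $\Sq$ is fully faithful.

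\begin{definition}
A double category $\bD$ is \emph{directed} if it lies in the essential image of $\Sq$. It is \emph{isotropic} if both $\bD$ and $\bD^\hop$ are directed.
\end{definition}

\begin{lemma}\label{directed}
\begin{enumerate}[\normalfont(1)]
\item A double category is directed if and only if it is complete, every vertical arrow has a companion, and every horizontal arrow is a companion.
\item The double category $\Sq(\mK)$ is isotropic if and only if $\mK$ has adjoints.
\item The directed and the isotropic double categories form accessible localizations of the category of bisimplicial spaces. The isotropic ones are stable under exchanging and reversing the variables.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The double category $\Sq(\mK)$ is complete because $\boxtimes$ preserves colimits, and its companions were described above. Conversely, let $\bD$ satisfy the conditions, and write $\bD=\check C(K\to\mK)$ by Theorem \ref{loubaton}. The Segal space $\bD_{a,\bullet}$ arises from the category $\iota_1\Fun^\lax([a],\mK)$ by replacing its space of objects with $\Map([a],K)$. Since it is complete, $\Map([a],K)\to\Map([a],\mK)$ is a monomorphism. This map is surjective on components for $a=0$ by essential surjectivity, and for $a=1$ because every horizontal arrow is a companion. So $K\simeq\iota_1\mK$.

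(2): Apply (1) to $\Sq(\mK)^\hop$. The two conditions on arrows ask for the two adjoints of each $1$-cell.

(3): The functor $\Sq$ is a fully faithful right adjoint between presentable categories, and an intersection of two accessible localizations is one. The conditions in (1) are invariant under exchanging the variables and under reversing both. This gives the last claim.
\end{proof}

For a double category $\bD$ let $\bD^h$ be the part whose vertical arrows are identities:
\[
\bD^h_{a,b}=\bD_{a,b}\times_{(\bD_{a,0})^{b+1}}(\bD_{0,0})^{b+1}.
\]
The next lemma says that, in certain families, no information is lost by passing to this part.

\begin{lemma}\label{fold}
Let $I$ and $I'$ be small categories, and let $0$ be a final object of $I$. Consider the presheaves $Y$ of double categories on $I\times I'$ such that, for all $(\ba,\bb)\in I\times I'$,
\begin{enumerate}[\normalfont(1)]
\item $Y(0,\bb)$ is directed;
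\item $Y(0,\bb)\to Y(\ba,\bb)$ is an equivalence on vertical categories.
\end{enumerate}
On the full subcategory of these presheaves, the functor $Y\mapsto Y^h$ is fully faithful.
\end{lemma}

\begin{proof}
By (1) and (2), every vertical arrow of $Y(\ba,\bb)$ has a companion. By Theorem \ref{loubaton}, $Y=\check C(K\to\mK)$ for a presheaf of essentially surjective functors. Here $K$ is constant along $I$, and $K(0,-)\simeq\iota_1\mK(0,-)$. The formula for $\check C$ gives $Y^h=\check C(\iota_0K\to\mK)$, and $\iota_0K\to\mK$ is again essentially surjective.

Let $Y'=\check C(K'\to\mK')$ be a second such presheaf. By Theorem \ref{loubaton},
\[
\Map(Y,Y')\simeq\Map(\mK,\mK')\times_{\Map(K,\mK')}\Map(K,K').
\]
Since $K$ is constant along $I$, it is left Kan extended from $\{0\}\times I'$. So $\Map(K,K')\to\Map(K,\mK')$ is the map
\[
\Map(K(0,-),\iota_1\mK'(0,-))\to\Map(K(0,-),\mK'(0,-)),
\]
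which is an equivalence. Hence $\Map(Y,Y')\simeq\Map(\mK,\mK')$. The same argument with $\iota_0K$ and $\iota_0K'$ gives $\Map(Y^h,Y'^h)\simeq\Map(\mK,\mK')$, compatibly with the first equivalence.
\end{proof}

\subsection{The grid nerve}

An \emph{$n$-uple category} is a presheaf on $\Delta^n$ that is a complete Segal space in each variable. These form the tensor power $\Cat^{\otimes n}$ in $\PrL$. For $i<j$, an \emph{$(i,j)$-slice} is a double category obtained by fixing all variables other than the $i$-th and the $j$-th.

\begin{definition}
An $n$-uple category is \emph{directed} if its $(i,i+1)$-slices are directed for all $i<n$. It is \emph{isotropic} if its $(i,j)$-slices are isotropic for all $i<j$.
\end{definition}

The grid nerve $N:n\Cat\to\Cat^{\otimes n}$ is right adjoint to the functor that sends $(K_1,\dots,K_n)$ to $K_1\boxtimes\cdots\boxtimes K_n$. The $(i,i+1)$-slices of $N(C)$ are
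\begin{equation}\label{slices}
\Sq\bigl(\iota_2\Fun^\lax(K,\Fun^\oplax(K',C))\bigr),
\end{equation}
where $K=[a_1]\boxtimes\cdots\boxtimes[a_{i-1}]$ and $K'=[a_{i+2}]\boxtimes\cdots\boxtimes[a_n]$. So $N(C)$ is directed.

\begin{proposition}\label{grid}
The grid nerve is an equivalence from $n\Cat$ to the category of directed $n$-uple categories.
\end{proposition}

\begin{proof}
We use induction on $n$, the cases $n\le1$ being clear. Let $X$ be directed.

The vertical and the horizontal category of $\Sq(\mK)$ are both $\iota_1\mK$, naturally in $\mK$. As $\Sq$ is fully faithful, we obtain equivalences
\[
X(\dots,0,m,\dots)\simeq X(\dots,m,0,\dots),
\]
natural in $m$ and in all other variables. An $(i,n)$-slice in which the variables $i+1,\dots,n-1$ are zero is therefore equivalent to an $(i,i+1)$-slice, and so is directed.

For $0\le i\le n-1$, $\bc\in\Delta^i$ and $\ba\in\Delta^{n-1-i}$, put
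\[
Y^i(\bc,\ba,m)=X(\bc,\ba,m)\times_{X(\bc,\ba,0)^{m+1}}X(\bc,0,0)^{m+1}.
\]
Thus $Y^{n-1}=X$. For $i\ge1$, regard $Y^i$ as a presheaf of double categories in the variables $i$ and $n$, indexed by $\ba$ and by the first $i-1$ variables $\bb$. At $\ba=0$ it agrees with $X$, so it is directed by the previous paragraph. At $m=0$ it is $X(\bc,0,0)$, which does not depend on $\ba$. So Lemma \ref{fold} applies. Pasting pullbacks gives $(Y^i)^h=Y^{i-1}$. Hence the functor
\[
G_n:X\mapsto Y^0
\]
is fully faithful on directed $n$-uple categories.

Directed $(n-1)$-uple categories are closed under limits and include the constant presheaves. So $G_nX$, as a simplicial object in the last variable, is a Segal object in directed $(n-1)$-uple categories. Its object of objects is constant, and its underlying Segal space $X(0,\dots,0,\bullet)$ is complete. By induction, $G_nX$ is therefore an $n$-category. By (G3), $G_nN(C)\simeq C$ naturally in $C$. So $G_n$ is fully faithful and essentially surjective, and $N$ is its inverse.
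\end{proof}

\begin{remark}\label{globular}
Let $G_j$ denote the same construction applied to the first $j$ variables. The proof shows that $G_2\cdots G_nN(C)$ is the $n$-fold complete Segal space of $C$, in which the $j$-th variable indexes the cells of dimension $n+1-j$. Each $G_j$ is equivariant for the action of $O(1)^n$ by reversal of variables.
\end{remark}

\section{Higher categories with adjoints}

\subsection{Adjoints and companions of lax squares}

The computations take place in dimension three. The idea is to cut a lax square into a globular square and two corners, and to treat the pieces separately.

\begin{lemma}\label{three}
Let $E$ be a $3$-category with adjoints.
\begin{enumerate}[\normalfont(1)]
\item The $2$-categories $\iota_2\Fun^\lax([1],E)$ and $\iota_2\Fun^\oplax([1],E)$ have adjoints.
\item The double category $\bM_{a,b}=\Map([a]\boxtimes[1]\boxtimes[b],E)$ is directed.
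\end{enumerate}
\end{lemma}

\begin{proof}
(1): In one of the two $2$-categories, a morphism from $p:x\to y$ to $q:x'\to y'$ is a triple
\[
(f:x\to x',\quad g:y\to y',\quad \alpha:qf\Rightarrow gp),
\]
and morphisms compose by pasting. It suffices to treat this $2$-category, since the other is obtained by (G2) on passing to $E^\co$.

Call a morphism \emph{globular} if $f$ and $g$ are identities. The globular morphisms come from the fibers over $E\times E$. By Lemma \ref{collapse}, each fiber is $\Mor_E(x,y)$ or its total dual. So globular morphisms have both adjoints.

Let $u:s\to t$ be left adjoint to $v$, with unit $\eta$ and counit $\epsilon$. There are adjunctions
\begin{align}
\bigl((u,\id,1):u\to\id_t\bigr)\ &\dashv\ \bigl((v,\id,\epsilon):\id_t\to u\bigr),\label{corner1}\\
\bigl((\id,u,1):\id_s\to u\bigr)\ &\dashv\ \bigl((\id,v,\eta):u\to\id_s\bigr).\label{corner2}
\end{align}
Their units and counits are $(\eta,1)$, $(\epsilon,1)$ in the first case and $(1,\eta)$, $(1,\epsilon)$ in the second. It is enough to verify this in the strict $2$-category $\Adj$. There the condition that these pairs be modifications is either trivial or the identity $\epsilon u\circ u\eta=1$, and the triangle identities hold componentwise.

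The adjunction \eqref{corner1} lies in the fiber of the target functor over $t$. Postcomposition with an arrow $t\to y'$ is a functor out of this fiber, induced by the long edge $[1]\to[2]$, and so it preserves the adjunction. Likewise \eqref{corner2} may be precomposed with any arrow $x\to s$.

Every morphism $(f,g,\alpha)$ factors as
\begin{equation}\label{factor}
p\xrightarrow{(\id,g,1)}gp\xrightarrow{(\id,\id,\alpha)}qf\xrightarrow{(f,\id,1)}q.
\end{equation}
The outer morphisms are left adjoints, by \eqref{corner2} for $u=g$ and \eqref{corner1} for $u=f$. The middle one is globular. So $(f,g,\alpha)$ has a right adjoint.

Now choose left adjoints $f^L$ and $g^L$, and let $\alpha':g^Lq\Rightarrow pf^L$ be the mate of $\alpha$. By the mate correspondence, $(f,g,\alpha)$ also factors as
\[
p\xrightarrow{(f,\id,p\epsilon)}pf^L\xrightarrow{(\id,\id,\alpha')}g^Lq\xrightarrow{(\id,g,\eta q)}q.
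\]
The outer morphisms are right adjoints, by \eqref{corner1} for $u=f^L$ and \eqref{corner2} for $u=g^L$. So $(f,g,\alpha)$ has a left adjoint.

(2): The double category $\bM$ is complete. Its vertical arrows are the morphisms of $\Fun^\oplax([1],E)$, and its horizontal arrows are those of $\Fun^\lax([1],E)$. By \eqref{factor} and its dual, every arrow of either kind is a composite of commutative squares and a globular square.

The commutative squares lie in the image of the map
\[
\Map([a]\times[1]\times[b],E)\to\bM_{a,b}
\]
induced by the projection from the Gray product to the cartesian product. Its source is $\Sq(\Fun([1],\iota_1E))$, which is directed.

The globular squares lie in the fibers of $\bM\to\Sq(\iota_2E)\times\Sq(\iota_2E)$ over pairs of objects $(x,y)$. By Lemma \ref{collapse}, such a fiber is
\[
\Map([a]\boxtimes[b]^\op,\Mor_E(x,y))=\Sq(\Mor_E(x,y))^\hop_{a,b}.
\]
It is directed by Lemma \ref{directed}(2), because $\Mor_E(x,y)$ has adjoints.

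Companions are preserved by maps and by composition. So every vertical arrow of $\bM$ has a companion and every horizontal arrow is one. We conclude by Lemma \ref{directed}(1).
\end{proof}

\begin{proposition}\label{arrows}
Let $n\ge1$, let $C$ be an $n$-category with adjoints, and let $m\ge0$. Then the $(n-1)$-categories $\iota_{n-1}\Fun^\lax([m],C)$ and $\iota_{n-1}\Fun^\oplax([m],C)$ have adjoints.
\end{proposition}

\begin{proof}
The case $m=0$ is clear. Since $(n-1)\Cat^\adj$ is closed under limits, it remains to treat $m=1$. We use induction on $n$; there is nothing to prove for $n\le2$.

Let $P$ be as in (G4). By (G1), $\iota_kPC\simeq\iota_kP(\iota_{k+1}C)$ for every $k$. So the $1$-cells of $PC$ have adjoints by Lemma \ref{three}(1) for $E=\iota_3C$. By (G4), $\iota_{n-2}\Mor_{PC}(p,q)$ is a limit of $(n-2)$-categories of the forms $\iota_{n-2}M$ and $\iota_{n-2}P'M$, where $M$ is a morphism $(n-1)$-category of $C$. These have adjoints by induction, and hence so does the limit.
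\end{proof}

\subsection{Adjoints and isotropy}

\begin{theorem}\label{isotropy}
For an $n$-category $C$ the following are equivalent.
\begin{enumerate}[\normalfont(a)]
\item $C$ has adjoints.
\item The $(i,i+1)$-slices of $N(C)$ are isotropic for all $i<n$.
\item $N(C)$ is isotropic.
\end{enumerate}
The grid nerve is an equivalence from $n\Cat^\adj$ to the category of isotropic $n$-uple categories.
\end{theorem}

\begin{proof}
We may assume $n\ge2$. Clearly (c) implies (b).

Assume (a). The $2$-category in \eqref{slices} arises from $C$ by applying $n-2$ functors of the form $\Fun^\lax([m],-)$ or $\Fun^\oplax([m],-)$ and taking $\iota_2$. It has adjoints by $n-2$ applications of Proposition \ref{arrows}. By Lemma \ref{directed}(2), we obtain (b).

Assume (b). The case $i=1$ says that $\iota_2\Fun^\oplax(K,C)$ has adjoints for $K=[a_3]\boxtimes\cdots\boxtimes[a_n]$. These objects generate $(n-2)\Cat$ under colimits by Proposition \ref{grid}. Since $2\Cat^\adj$ is closed under limits, we obtain:
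\begin{equation}\label{test}
\iota_2\Fun^\oplax(K,C)\text{ has adjoints for every }K\in(n-2)\Cat.
\end{equation}
Taking $K$ to be the point shows that $\iota_2C$ has adjoints. If $n>2$, the fiber formula in (G3) shows that each $\Mor_C(x,y)$ satisfies \eqref{test} with $n-1$ in place of $n$. By induction, \eqref{test} implies (a).

It remains to show that (b) implies (c). First let $n=3$, and let $X$ be any $3$-uple category whose $(1,2)$- and $(2,3)$-slices are isotropic. By Proposition \ref{grid}, $X=N(E)$ for a $3$-category $E$, and $E$ has adjoints by what we just proved. The $(1,3)$-slice of $X$ at $a_2=0$ is $\Sq(\iota_2E)$. The slice at $a_2=1$ is directed by Lemma \ref{three}(2). The remaining slices are limits of these. So all $(1,3)$-slices of $X$ are directed.

By Lemma \ref{directed}(3), the $3$-uple category obtained from $X$ by reversing the third variable satisfies the same hypotheses. So its $(1,3)$-slices are directed as well. Therefore the $(1,3)$-slices of $X$ are isotropic.

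For general $n$, we show by induction on $j-i$ that the $(i,j)$-slices of $N(C)$ are isotropic. Let $j-i\ge2$, and fix all variables other than those numbered $i$, $i+1$ and $j$. The $(i,i+1)$-slices of the resulting $3$-uple category are isotropic by (b), and its $(i+1,j)$-slices are isotropic by induction. The case $n=3$ gives the claim.

Isotropic $n$-uple categories are directed, so the last statement follows from Proposition \ref{grid}.
\end{proof}

\subsection{The hyperoctahedral action}

\begin{notation}
A \emph{signed set} is a finite set with a free involution. Let $\bF$ be the category of signed sets and equivariant injections, which is symmetric monoidal under disjoint union. We write $\langle n\rangle$ for the standard signed set with $n$ orbits. Its automorphism group is $H_n$. The core $\bF^\simeq=\coprod_nBH_n$ is the free symmetric monoidal category on an object with an action of $O(1)$.
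\end{notation}

\begin{theorem}\label{action}
There is a lax symmetric monoidal functor $\mA:\bF^\simeq\to\PrL$ with $\mA_{\langle n\rangle}\simeq n\Cat^\adj$ and the following properties.
\begin{enumerate}[\normalfont(1)]
\item The subgroup $O(1)^n\subset H_n$ acts by the dualities, the $j$-th factor reversing the cells of dimension $n+1-j$.
\item The localization $L:\bigoplus_nn\Cat\to\bigoplus_nn\Cat^\adj$ is a graded monoidal functor, where the source carries the Gray tensor product and the target carries the product given by $\mA$.
\end{enumerate}
\end{theorem}

\begin{proof}
The object $\Cat\in\PrL$, with its involution $\op$, determines a symmetric monoidal functor $V\mapsto\Cat^{\otimes V}$ on $\bF^\simeq$. The group $H_n$ acts on $\Cat^{\otimes n}$ by permuting and reversing variables. By Lemma \ref{directed}(3), the isotropic objects form a full subcategory $\mA_V\subset\Cat^{\otimes V}$ that is stable under this action.

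Choose a set $W$ of morphisms of $\Cat\otimes\Cat$ whose local objects are the isotropic double categories. Then $\mA_V$ is the localization at the morphisms $w\otimes Z$, where $w\in W$ is placed in any two variables and $Z$ is any object in the remaining variables. This class is closed under external products with arbitrary objects. So the localizations are compatible with the functors
\[
\Cat^{\otimes V}\otimes\Cat^{\otimes V'}\to\Cat^{\otimes(V\sqcup V')}.
\]
A lax symmetric monoidal functor on $\bF^\simeq$ is an $\bF^\simeq$-monoidal category, so \cite[Proposition 2.2.1.9]{HA} applies. It makes $V\mapsto\mA_V$ lax symmetric monoidal and the localization a symmetric monoidal transformation. Theorem \ref{isotropy} identifies $\mA_{\langle n\rangle}$ with $n\Cat^\adj$.

Property (1) follows from Remark \ref{globular}. For (2), note that $\bigoplus_n\Cat^{\otimes n}$ is the free graded algebra in $\PrL$ on $\Cat$ in degree one. It therefore maps monoidally to $\bigoplus_nn\Cat$, by the left adjoints of the grid nerves. This functor is a localization by Proposition \ref{grid}. The monoidal localization $\bigoplus_n\Cat^{\otimes n}\to\bigoplus_n\mA_{\langle n\rangle}$ inverts more morphisms, so it factors monoidally through $\bigoplus_nn\Cat$. By Theorem \ref{isotropy} the induced functor is $L$.
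\end{proof}

\begin{corollary}
The homomorphism $H_n\to\pi_0\mathrm{Aut}(n\Cat^\adj)$ factors through the determinant. In particular, for $1\le k,l\le n$, reversing the $k$-cells and reversing the $l$-cells of an $n$-category with adjoints give naturally equivalent results.
\end{corollary}

\begin{proof}
Let $n\ge2$. Let $\tau$ exchange the first two variables, and let $r_j$ reverse the $j$-th. The functors $G_3,\dots,G_n$ of Remark \ref{globular} commute with $\tau$. By (G2), exchanging the variables of $\Sq(\mK)$ gives $\Sq(\mK^\co)$. So $\tau$ acts by reversing the $n$-cells, as does $r_1$. In the quotient of $H_n$ by the relation $\tau=r_1$ we have $r_2=\tau r_1\tau=r_1$. Conjugating shows that all $r_j$ and all transpositions become equal. So this quotient is $O(1)$, by way of the determinant.
\end{proof}

\section{Categorical spectra with adjoints}

\subsection{Colimits over signed injections}

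We regard the poset $\bN$ as the subcategory of $\bF$ consisting of the standard inclusions $\langle n\rangle\to\langle n\rangle\sqcup\langle1\rangle$.

\begin{lemma}\label{semistable}
Let $F$ be a functor from $\bF$ to a category with small colimits. Suppose that the inclusions $\langle n\rangle\to\langle1\rangle\sqcup\langle n\rangle$ induce an equivalence
\[
\colim_{n\in\bN}F(\langle n\rangle)\to\colim_{n\in\bN}F(\langle1\rangle\sqcup\langle n\rangle).
\]
Then the canonical map $c:\colim_\bN F\to\colim_\bF F$ is an equivalence.
\end{lemma}

\begin{proof}
Put $G(V)=\colim_nF(V\sqcup\langle n\rangle)$. The map $G(\langle k\rangle)\to G(\langle1\rangle\sqcup\langle k\rangle)$ is the given equivalence with the first $k$ terms of both sequences omitted. Hence $G(\emptyset)\to G(V)$ is an equivalence for every $V$, and $G$ inverts all morphisms. Both $\bN$ and $\bF$ have an initial object, so both colimits of $G$ are $G(\emptyset)$. The natural map $F\to G$ gives a commutative square
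\[
\begin{array}{ccc}
\colim_\bN F&\xrightarrow{\ t\ }&\colim_\bN G\\[2pt]
{\scriptstyle c}\big\downarrow&&\big\downarrow{\scriptstyle\simeq}\\[2pt]
\colim_\bF F&\xrightarrow{\ s\ }&\colim_\bF G.
\end{array}
\]
The map $t$ is $\colim_mF(\langle m\rangle)\to\colim_{m,n}F(\langle m\rangle\sqcup\langle n\rangle)$. The symmetry of the disjoint union identifies it with $G(\emptyset)\to\colim_\bN G$, so it is an equivalence. Thus $s$ has a right inverse. It also has a left inverse, induced by the functor $\sqcup:\bF\times\bN\to\bF$. So $s$ is an equivalence, and therefore so is $c$.
\end{proof}

\subsection{The symmetric monoidal structure}

Let $\wedge$ be the Gray smash product on $\infty\Cat_*$, and let $\vec S=[1]/\partial[1]$ be the directed circle, the category freely generated by an endomorphism. By (G3), the right adjoint of $-\wedge\vec S$ is $\Omega X=\Mor_X(*,*)$. By Lemma \ref{collapse} there is a natural equivalence
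\begin{equation}\label{half}
\vec S\wedge X\simeq X^\coop\wedge\vec S.
\end{equation}

The category $\CatSp$ of categorical spectra is the limit of copies of $\infty\Cat_*$ along $\Omega$. Equivalently, it is the telescope in $\PrL$ of right multiplication by $\vec S$, and so it is a left module over $\infty\Cat_*$. We use the following theorem of \cite{Mas}, stated in the conventions of \cite{GH}.

\begin{theorem}[Masuda]\label{masuda}
This module structure is induced by a presentably monoidal structure on $\CatSp$ for which $\Sigma^\infty:\infty\Cat_*\to\CatSp$ is monoidal. The object $\Sigma^\infty\vec S$ is invertible.
\end{theorem}

\begin{notation}
For $d\in\mathbb Z$, let $\mT_d\subset\CatSp$ consist of those $X$ such that $X_n$ is an $(n+d)$-category whenever $n+d\ge0$. Let $\mT_d^\adj\subset\mT_d$ consist of those for which these $(n+d)$-categories have adjoints. We put $\CatSp^\adj=\mT_0^\adj$.
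\end{notation}

In $\PrL$ we have $\mT_d=\colim_n(n+d)\Cat_*$ and $\mT_d^\adj=\colim_n(n+d)\Cat^\adj_*$. The inclusion $\mT_d\subset\CatSp$ preserves colimits, because it has a right adjoint given by levelwise cores. Its image is generated under colimits by the objects $\Sigma^\infty X\otimes(\Sigma^\infty\vec S)^{-n}$ with $X\in(n+d)\Cat_*$. So (G1) and \eqref{half} give $\mT_d\otimes\mT_e\subset\mT_{d+e}$. In particular, $\mT_0$ is a monoidal subcategory of $\CatSp$.

\begin{theorem}\label{symmetric}
The category $\CatSp^\adj$ carries a presentably symmetric monoidal structure for which the localization $\mT_0\to\CatSp^\adj$ is monoidal.
\end{theorem}

A monoidal localization determines the monoidal structure of its target. So the symmetric monoidal structure of the theorem refines the product induced from $\CatSp$.

\begin{proof}
\emph{Construction.} The category $\bF$ is the symmetric monoidal envelope of the operad with one color, one nullary operation, unary operations $O(1)$, and no others. Its algebras are the $\mathbb E_0$-algebras with an action of $O(1)$.

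The object $\vec S\in\Cat_*$ is equivalent to its opposite and has a contractible space of automorphisms. So it is uniquely a homotopy fixed point for $\op$. The pair $(\Cat_*,\vec S)$ therefore determines a symmetric monoidal functor $V\mapsto\Cat_*^{\otimes V}$ from $\bF$ to pointed presentable categories. An injection acts by taking the external product with $\vec S$ in each new variable.

As in the proof of Theorem \ref{action}, external products preserve the local equivalences. We obtain a lax symmetric monoidal functor
\[
V\mapsto\mA_{V,*}
\]
on $\bF$. By Theorem \ref{action}(2), it sends the standard inclusion $\langle n\rangle\to\langle n\rangle\sqcup\langle1\rangle$ to $L(-\wedge\vec S)$. The colimit functor is symmetric monoidal for Day convolution, so
\[
\mM=\colim_{V\in\bF}\mA_{V,*}
\]
is a presentably symmetric monoidal category.

\emph{The underlying category.} We verify the hypothesis of Lemma \ref{semistable}. The map in question is the functor $\mT_0^\adj\to\mT_1^\adj$ induced by $L(\vec S\wedge-)$. Its right adjoint is a restriction of the right adjoint $R$ of left multiplication by $\vec S$ on $\CatSp$. The functor $R$ is an equivalence by Theorem \ref{masuda}. It is computed levelwise by the right adjoint of $\vec S\wedge-$, so \eqref{half} gives
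\[
(RX)_n\simeq(\Omega X_n)^\coop\simeq(X_{n-1})^\coop\qquad(n\ge1).
\]
Dualities preserve dimension and the existence of adjoints. Hence $RX$ lies in $\mT_0^\adj$ if and only if $X$ lies in $\mT_1^\adj$, and $R$ restricts to an equivalence between these subcategories. Lemma \ref{semistable} now gives an equivalence
\begin{equation}\label{telescope}
\CatSp^\adj=\colim_{n\in\bN}\mA_{\langle n\rangle,*}\xrightarrow{\ \simeq\ }\mM.
\end{equation}

\emph{The underlying monoidal structure.} Consider the graded presentably monoidal categories
\[
\mN=\bigoplus_{n\ge0}n\Cat_*,\qquad\mT=\bigoplus_{d\in\mathbb Z}\mT_d.
\]
The functor $\Sigma^\infty:\mN\to\mT$ is monoidal. It exhibits the left $\mN$-module $\mT$ as the telescope of right multiplication by $\vec S$, placed in degree one.

By Theorem \ref{action}(2), the functors $n\Cat_*\to\mA_{\langle n\rangle,*}\to\mM$ form a monoidal functor $\mN\to\mM$. The morphism $\emptyset\to\langle1\rangle$ identifies the image of $\vec S$ with the unit. So $\mM\otimes_\mN\mT$ is a telescope of identity functors, and
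\[
\mM\to\mM\otimes_\mN\mT
\]
is an equivalence of left $\mM$-modules. The right action of $\mT$ on the target thus defines a monoidal left adjoint $\mT\to\mM$. On $\mT_0=\colim_nn\Cat_*$ this functor is induced by the functors $n\Cat_*\to\mA_{\langle n\rangle,*}\to\mM$ and the standard inclusions in $\bF$. So it is the localization $\mT_0\to\CatSp^\adj$ followed by \eqref{telescope}. Hence this localization is monoidal.
\end{proof}

\begin{corollary}\label{universal}
Let $\mV$ be a pointed presentably symmetric monoidal category. The space of symmetric monoidal left adjoints $\CatSp^\adj\to\mV$ is equivalent to the space of left adjoints $J:\Cat\to\mV$ equipped with an equivalence
\[
\mathrm{cofib}\bigl(J(\partial[1])\to J([1])\bigr)\simeq\mathbf 1_\mV,
\]
such that the double category $\Map_\mV(J([a])\otimes J([b]),Z)$ is isotropic for every $Z\in\mV$.
\end{corollary}

\begin{proof}
Lemma \ref{semistable} holds, with the same proof, for the category $\mathrm{FI}$ of finite sets and injections. So the symmetric monoidal functor $\colim_{\mathrm{FI}}\mA_{V,*}\to\mM$ is an equivalence. Among pointed presentable categories, $\colim_{\mathrm{FI}}\Cat_*^{\otimes V}$ is the free commutative algebra on the $\mathbb E_0$-algebra $(\Cat_*,\vec S)$. Its maps to $\mV$ are the functors $J$ with an equivalence as displayed. The category $\colim_{\mathrm{FI}}\mA_{V,*}$ is its symmetric monoidal localization at the image of the set $W$ from the proof of Theorem \ref{action}. Finally, $J\otimes J$ inverts $W$ exactly when the stated double categories are isotropic.
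\end{proof}

\subsection{Fully dualizable objects}

A symmetric monoidal $n$-category \emph{has duals} if it has adjoints and all of its objects are dualizable. The fully dualizable objects of a symmetric monoidal $n$-category are the objects of its largest symmetric monoidal subcategory with duals \cite[\S2.3]{Lur}.

\begin{corollary}\label{dualizable}
Let $n\ge1$. The forgetful functor from symmetric monoidal $n$-categories with duals to $n\Cat^\adj$ lifts to the homotopy fixed points $(n\Cat^\adj)^{hH_n}$. Consequently, $H_n$ acts on the space of fully dualizable objects of a symmetric monoidal $n$-category, naturally for symmetric monoidal functors.
\end{corollary}

\begin{proof}
Let $\mC$ have duals. Its deloopings $B^k\mC$ form a categorical spectrum, functorially in $\mC$ \cite{Ste,Mas}. For $k\ge1$, the cells of $B^k\mC$ of positive dimension less than $k$ are invertible. Its $k$-cells have adjoints because the objects of $\mC$ have duals. So $B^k\mC$ is an $(n+k)$-category with adjoints. Putting $X_{n+k}=B^k\mC$ and $X_{n-k}=\Omega^k\mC$, we obtain an object $X\in\CatSp^\adj$ with $X_n=\mC$.

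Passing to right adjoints in \eqref{telescope} gives
\[
\CatSp^\adj\simeq\lim_{V\in\bF^\op}\mA_{V,*}.
\]
Restricting $X$ to $BH_n\subset\bF$ exhibits $X_n=\mC$ as a homotopy fixed point. The functor $\iota_0:\mA_{\langle n\rangle}\to\mS$ is evaluation at $(0,\dots,0)$, which is $H_n$-invariant. It therefore carries homotopy fixed points to spaces with an action of $H_n$.
\end{proof}

\begin{example}\label{J}
Let $\mC=\Omega^\infty E$ be the Picard groupoid of a connective spectrum $E$. The classifying space of $\vec S$, with the involution induced by $\op$, is the circle with its reflection. So on the constant presheaves $\mS_*\subset\mA_{V,*}$, the right adjoint transition functors are the loop functors for the spheres $S^V$ of signed permutation representations. The assignment
\[
V\mapsto\Omega^\infty(S^V\wedge\Sigma^{-n}E)
\]
is thus an object of the limit above, and it restricts to $X$ on $\bN$. Hence $H_n$ acts on $\Omega^\infty E$ through $H_n\subset O(n)$ and the $J$-homomorphism. This agrees with the action that the cobordism hypothesis predicts in this case \cite[\S2.4]{Lur}.
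\end{example}

\end{document}
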